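\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\eps{\varepsilon}
\def\ii{\mathrm i}
\def\jj{\mathbf j}
\def\TT{\mathbf T}
\def\K{\mathcal K}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\J{\mathcal J}
\def\dd{\mathfrak d}
\def\FF{\mathfrak F}
\def\BB{\mathfrak B}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Stochastic Ginzburg-Landau vortices]{Vortex Motion and Annihilation in the Stochastic Ginzburg-Landau Equation}
\author{Claude}
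\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the parabolic Ginzburg-Landau equation with Stratonovich transport noise in a bounded planar domain. We prove that, as the core size tends to zero, vortices of degree $\pm1$ follow the gradient flow of the renormalized energy while being advected by the noise. This confirms a conjecture of Chugreeva and Melcher. The convergence is in probability and uniform in time. It holds under Dirichlet and Neumann conditions, allows excess energy of leading order at the vortices, and continues through annihilations. The proof conjugates the equation by the flow of the noise, which yields a random PDE for a flat metric and makes the space-time Jacobian available path by path.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central task of Ginzburg-Landau theory is to reduce a field equation to a finite-dimensional law for its topological defects. The basic model is the heat flow of the energy
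\[
E(u)=\int_D e(u)\,dx,\qquad e(u)=\frac12|\nabla u|^2+V(u),\qquad V(u)=\frac{(1-|u|^2)^2}{4\eps^2},
\]
for maps $u:D\subset\R^2\to\mathbb C$. Throughout, $L=\log(1/\eps)$, and
\[
f(u)=\Delta u+\eps^{-2}(1-|u|^2)u
\]
is the negative $L^2$-gradient of $E$. A vortex of degree $\pm1$ costs the energy $\pi L$, and vortices interact through the renormalized energy $W$ of Bethuel, Brezis and H\'elein \cite{BBH}. For the flow $\partial_tu=Lf(u)$, their positions obey $\pi\dot a_j=-\nabla_{a_j}W$ in the limit $\eps\to0$ \cite{Lin,JSdyn,SSgamma}. Collisions were analysed by Bethuel, Orlandi and Smets \cite{BOS1,BOS2} and by Serfaty \cite{Serfaty}.

The stochastic Ginzburg-Landau equation
\begin{equation}\label{SGL}
du=L f(u)\,dt+\sum_{\alpha=1}^N(F_\alpha\cdot\nabla)u\circ dB^\alpha
\end{equation}
describes vortices in a randomly stirred medium. Chugreeva and Melcher \cite{CM} proved that it is well posed, that the Jacobians of the solutions are tight at each fixed time, and that their limits are sums of Dirac masses with integer weights. They conjectured the motion law
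\begin{equation}\label{SDE}
da_j=-\frac1\pi\nabla_{a_j}W(a)\,dt-\sum_{\alpha=1}^NF_\alpha(a_j)\circ dB^\alpha ,
\end{equation}
and verified it for a constant field on the torus, where a translation removes the noise. (In \cite{CM} the noise term of \eqref{SDE} is printed with the opposite sign, which gives a process with the same law.) To our knowledge the conjecture has remained open for non-constant fields. For the scalar Allen-Cahn equation, tightness under transport noise is due to R\"oger and Weber \cite{RW}, and sharp interface limits under regularized additive noise are found for example in \cite{Weber,XZ}.

There are two obstacles. First, the It\^o correction of the energy is of order $L$. In unit time the noise therefore injects as much energy as a vortex carries, whereas $W$ enters the energy at order one. Second, $u$ has no time derivative. As observed in \cite{CM}, this leaves the space-time Jacobian, a basic tool of the deterministic theory, without an obvious meaning.

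In this work we prove the conjecture for vortices of degree $\pm1$, and we follow them through every interior collision whose net degree is $0$ or $\pm1$.

Our starting point is the method of Goldys, Jiao and Melcher \cite{GJM} for the stochastic Landau-Lifshitz-Gilbert equation. They conjugate by the solution operator of the noise alone and obtain a random PDE whose coefficients are a pure gauge. These coefficients are rough in time but negligible on small scales, so that deterministic compactness arguments apply to each path. For \eqref{SGL} the solution operator is a flow of diffeomorphisms, and the pure gauge is a flat metric. This change of variables was used in \cite{CM,RW} to solve the equation for fixed $\eps$. Here we use it in the singular limit. The transformed solution has a time derivative, and on time windows of length $1/L$ the metric is almost Euclidean. On such windows the product estimate of Sandier and Serfaty \cite{SSprod} applies pathwise, and it shows that the phase waves created by the noise are negligible.

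The first obstacle is removed by weighting the energy with the squared distance to the solution of \eqref{SDE}. The injected energy is then bounded by the weighted energy itself, and the dissipation has the right sign. We never need to know how the two balance. Quadratic weights go back to \cite{JSdyn}. Their use to detect annihilation, and the reduction of the phase to a linear heat equation, are ideas of \cite{BOS1,BOS2}. Our analysis at fixed time adapts arguments of \cite{BBH,Struwe,Serfaty}, and we give it in full.

\subsection{Setting}\label{Section: setting}
Let $D$ be bounded, smooth and simply connected. Let $B^1,\dots,B^N$ be independent Brownian motions for a filtration satisfying the usual conditions, and let $F_\alpha\in C_c^{3,\beta}(D;\R^2)$ for some $\beta>0$. We impose either the Dirichlet condition $u=g$ with $g\in C^\infty(\partial D;\mathbb S^1)$, or the Neumann condition $\partial_\nu u=0$.

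A map $u\in H^1(D;\mathbb C)$ is \emph{admissible} if $|u|\le1$ and, in the Dirichlet case, $u=g$ on $\partial D$. It is \emph{$H^2$-admissible} if in addition $u\in H^2$ and, in the Neumann case, $\partial_\nu u=0$. We write $(\cdot,\cdot)$ for the real scalar product on $\mathbb C$ and $\|\cdot\|$ for the norm of $L^2(D)$. The current, Jacobian, rescaled energy measure and stress tensor are
\begin{gather*}
\jj(u)=(\ii u,\nabla u),\qquad Ju=\tfrac12\curl \jj(u),\qquad \mu(u)=L^{-1}e(u)\,dx,\\
\TT(u)=\nabla u\otimes\nabla u-e(u)I .
\end{gather*}
For $u\in H^2$ we have
\begin{equation}\label{identities}
\dv\TT=(f,\nabla u),\qquad \operatorname{tr}\TT=-2V,\qquad \dv\jj=(\ii u,f).
\end{equation}
Jacobians are measured in the norm
\[
\|\lambda\|_\flat=\sup\Big\{\int\zeta\,d\lambda:\ \zeta\in C_c^\infty(D),\ |\nabla\zeta|\le1\Big\}.
\]

We recall the canonical harmonic map; see \cite[Chapters I and VIII]{BBH} and, for the Neumann case, \cite{JSpirn}. Let $\xi_i\in D$ be finitely many distinct points and let $k_i\in\mathbb Z$, with $\sum k_i=\deg g$ in the Dirichlet case. There is a map $u_*:D\setminus\{\xi_i\}\to\mathbb S^1$ whose current $\jj_*$ satisfies
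\[
\dv\jj_*=0,\qquad \curl\jj_*=2\pi\sum_i k_i\delta_{\xi_i},
\]
with $u_*=g$, respectively $\jj_*\cdot\nu=0$, on $\partial D$. The renormalized energy is defined by
\[
\frac12\int_{D\setminus\bigcup B_s(\xi_i)}|\jj_*|^2\,dx=\pi\sum_i k_i^2\log\frac1s+W(\xi)+o(1),\qquad s\to0 .
\]
The representation by Green's functions gives
\begin{align}
\jj_*(x)&=\sum_ik_i\Big(\frac{(x-\xi_i)^\perp}{|x-\xi_i|^2}+\nabla_x^\perp H_1(x,\xi_i)\Big)+\jj_0(x),\label{jstar}\\
W(\xi)&=-\pi\sum_{i\ne l}k_ik_l\log|\xi_i-\xi_l|+\sum_{i,l}k_ik_lH_2(\xi_i,\xi_l)+\sum_ik_iH_0(\xi_i)+c.\label{Wform}
\end{align}
Here $H_1,H_2$ are smooth on $(\overline D\times D)\cup(D\times\overline D)$, $H_0$ is smooth on $D$, and $\jj_0$ is smooth on $\overline D$. The tensor $\TT_*=\jj_*\otimes\jj_*-\frac12|\jj_*|^2I$ is trace free and divergence free away from the $\xi_i$. For small $s$,
\begin{equation}\label{force}
\int_{\partial B_s(\xi_i)}\TT_*\mathbf n=\nabla_{\xi_i}W(\xi),
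\end{equation}
where $\mathbf n$ is the outer normal of the ball.

\subsection{Main result}
A \emph{configuration} $(a,d)$ consists of distinct points $a_1,\dots,a_n\in D$ and degrees $d_j\in\{-1,0,1\}$, with $\sum d_j=\deg g$ in the Dirichlet case. A point of degree zero does not enter $W$ and is merely transported by the noise. Such points mark places where energy may sit without a net vortex.

Let $\tau$ be the maximal time for which \eqref{SDE} has a solution with distinct points in $D$. By Lemma \ref{Lemma: limit} below, on $\{\tau<\infty\}$ each $a_j(t)$ either converges in $D$ or approaches $\partial D$ as $t\nearrow\tau$. If all points converge in $D$, we merge those with the same limit and add their degrees. We call $\tau$ a \emph{simple collision} if all points converge in $D$ and all merged degrees lie in $\{-1,0,1\}$.

\begin{definition}[Vortex process]\label{Defn: process}
The vortex process $(a(t),d(t))$ starting from a configuration $(a^0,d^0)$ solves \eqref{SDE} and is restarted from the merged configuration at each simple collision. Its lifetime $\tau^*\in(0,\infty]$ is the first maximal time that is not a simple collision.
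\end{definition}

Each collision lowers the number of points, so there are finitely many restarts. We compare a map with a configuration by means of
\[
\dd(u;a,d)=\int_D\dist(x,\{a_j\})^2\,d\mu(u)+\Big\|Ju-\pi\sum_jd_j\delta_{a_j}\Big\|_\flat .
\]

\begin{theorem}\label{Theorem: main}
Let $u_\eps^0$ be deterministic and admissible, and let $(a^0,d^0)$ be a configuration such that
\begin{equation}\label{data}
\limsup_{\eps\to0}L^{-1}E(u_\eps^0)<\infty,\qquad \lim_{\eps\to0}\dd(u_\eps^0;a^0,d^0)=0 .
\end{equation}
Let $u_\eps$ solve \eqref{SGL} with $u_\eps(0)=u_\eps^0$, and let $(a,d)$ be the vortex process driven by the same Brownian motions. Then for every $T<\infty$ and every random time $\sigma\le T$ with $\sigma<\tau^*$ a.s., the following hold in probability as $\eps\to0$:
\begin{enumerate}[(a),leftmargin=*]
\item $\displaystyle\sup_{0\le t\le\sigma}\dd\big(u_\eps(t);a(t),d(t)\big)\to0$,
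\item $\displaystyle\int_0^\sigma\Big|L^{-1}E(u_\eps(t))-\pi\sum_j|d_j(t)|\Big|\,dt\to0$.
\end{enumerate}
\end{theorem}

By Theorem \ref{Theorem: Jacobian}(a), condition \eqref{data} holds whenever $Ju^0_\eps\to\pi\sum_{j=1}^n d^0_j\delta_{a^0_j}$ with $d_j^0=\pm1$ and $E(u_\eps^0)\le\pi nL+o(L)$. This includes the well-prepared data of the deterministic theory. Condition \eqref{data} also allows any multiple of $L$ to be stored at the points $a_j^0$, and part (b) says that this excess is lost immediately.

\begin{corollary}\label{Coro: global}
In the Dirichlet case with $d_j^0=1$ for all $j$, the solution of \eqref{SDE} is global, and Theorem \ref{Theorem: main} holds with $\sigma=T$ for every $T$.
\end{corollary}

Section \ref{Section: transformation} introduces the transformation and the energy identity. In Section \ref{Section: estimates} we prove that the phase relaxes. Section \ref{Section: static} bounds the flux of the weighted energy at a fixed time. Theorem \ref{Theorem: main} and Corollary \ref{Coro: global} are proved in Section \ref{Section: proof}, and Section \ref{Section: remarks} describes what is left open. We fix $T$, let $\eps\to0$ along an arbitrary sequence, and usually omit the index $\eps$.

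\section{Transformation}\label{Section: transformation}

\subsection{The flow of the noise}
Let $\Phi_t$ solve
\[
d\Phi_t(y)=-\sum_\alpha F_\alpha(\Phi_t(y))\circ dB^\alpha,\qquad\Phi_0(y)=y .
\]
By \cite[Chapter 4]{Kunita}, $t\mapsto\Phi_t$ is a.s.\ a continuous path of $C^2$-diffeomorphisms of $\overline D$. These equal the identity outside the supports of the $F_\alpha$. The flow does not depend on $\eps$, and
\begin{equation}\label{modulus}
\lim_{h\to0}\ \sup_{s,t\le T+1,\ |t-s|\le h}\|\Phi_t\circ\Phi_s^{-1}-\mathrm{id}\|_{C^2}=0\quad\text{a.s.}
\end{equation}
We set $\J=\det D\Phi_t$ and $\Gamma=(D\Phi_t)^{-1}(D\Phi_t)^{-\top}$.

\subsection{Transformed equation}
By the It\^o-Wentzell formula, $v(t)=u(t)\circ\Phi_t$ turns \eqref{SGL} into
\begin{equation}\label{veq}
\partial_tv=L\,f(u)\circ\Phi_t=L\Big(\J^{-1}\dv(\J\Gamma\nabla v)+\eps^{-2}(1-|v|^2)v\Big),
\end{equation}
with the same boundary condition; see \cite[Section 3]{CM}. The operator in \eqref{veq} is uniformly parabolic with continuous coefficients, and it is the heat operator near $\partial D$. Linear theory \cite{LSU} and the maximum principle give, for admissible data, a unique global solution with $|v|\le1$ and
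\[
v\in H^1_{\rm loc}([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^2)\subset C([0,\infty);H^1).
\]
It is adapted, since $v|_{[0,t]}$ depends continuously on $\Phi|_{[0,t]}$. By the solution of \eqref{SGL} we mean $u(t)=v(t)\circ\Phi_t^{-1}$. In the setting of \cite{CM} this is the strong solution constructed there. Note that $u(t)$ is $H^2$-admissible for a.e.\ $t$.

In the next lemma $a(t)$ solves \eqref{SDE} on a stochastic interval on which it stays in a compact set of configurations. We write $b_j=-\pi^{-1}\nabla_{a_j}W(a)$ and
\[
\D_\alpha=-F_\alpha(x)\cdot\nabla_x-\sum_jF_\alpha(a_j)\cdot\nabla_{a_j}.
\]
Weights that do not depend on $a$ are included.

\begin{lemma}\label{Lemma: Ito}
Let $\varphi(a,x)$ be smooth and let $\mu_t=\mu(u(t))$. Then
\begin{align*}
d\int\varphi(a(t),\cdot)\,d\mu_t
&=\Big[-\int\varphi|f|^2dx-\int\nabla_x\varphi\cdot(f,\nabla u)\,dx\\
&\qquad+\sum_jb_j\cdot\int\nabla_{a_j}\varphi\,d\mu_t+Q\Big]dt+\sum_\alpha G_\alpha\,dB^\alpha ,
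\end{align*}
where, with $C$ depending only on the fields $F_\alpha$,
\[
|Q|+\sum_\alpha|G_\alpha|\le C\int\Big(|\varphi|+\sum_\alpha\big(|\D_\alpha\varphi|+|\D_\alpha^2\varphi|\big)\Big)d\mu_t .
\]
\end{lemma}

\begin{proof}
For a symmetric matrix field $P(a,x)$ and a function $p(a,x)$ put
\[
\widehat P=\J(D\Phi_t)^{-1}P(a(t),\Phi_t)(D\Phi_t)^{-\top},\qquad\widehat p=\J\,p(a(t),\Phi_t).
\]
Then
\begin{equation}\label{pullback}
\int\Big(\tfrac12P:\nabla u\otimes\nabla u+pV(u)\Big)dx=\int\Big(\tfrac12\widehat P:\nabla v\otimes\nabla v+\widehat p\,V(v)\Big)dy .
\end{equation}
Define
\[
\mathcal L_\alpha p=\D_\alpha p-(\dv F_\alpha)p,\qquad
\mathcal L_\alpha P=\D_\alpha P-(\dv F_\alpha)P+DF_\alpha P+P\,DF_\alpha^\top .
\]
The equations for $a$, $\Phi_t$ and $D\Phi_t$ give, for each $y$,
\[
d\widehat P=\Big(\sum_jb_j\cdot\nabla_{a_j}P+\frac12\sum_\alpha\mathcal L_\alpha^2P\Big)^{\wedge}dt+\sum_\alpha(\mathcal L_\alpha P)^\wedge\,dB^\alpha ,
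\]
and the same formula holds for $\widehat p$.

Take $P=\varphi I$ and $p=\varphi$. Along a partition of time, split each increment of the right-hand side of \eqref{pullback} into two parts. In the first, $v$ varies and the coefficients are frozen at the right endpoint. The coefficients are continuous in time with values in $C^1(\overline D)$, and $\widehat P$ is scalar near $\partial D$. We may therefore integrate by parts, and by \eqref{veq} these parts sum in the limit to the time integral of
\[
-L\int\varphi|f|^2dx-L\int\nabla_x\varphi\cdot(f,\nabla u)\,dx .
\]
In the second part, the coefficients vary and $v$ is frozen at the left endpoint. Since $\nabla v\otimes\nabla v$ and $V(v)$ are adapted and continuous in $L^1$, these parts converge in probability to the corresponding Lebesgue and It\^o integrals. We transform back by \eqref{pullback} and divide by $L$. The bound on $Q$ and $G_\alpha$ follows from the form of $\mathcal L_\alpha$.
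\end{proof}

With $\varphi=1$ we obtain $dE=-L\|f\|^2dt+O(E)\,dt+\sum_\alpha O(E)\,dB^\alpha$. The Burkholder-Davis-Gundy and Gronwall inequalities and \eqref{data} give, for small $\eps$,
\[
\E\sup_{t\le T+1}L^{-2}E(u(t))^2+\E\int_0^{T+1}\|f\|^2dt\le C .
\]
Hence the stopping times
\[
\theta_K=\inf\Big\{t:\ E(u(t))\ge KL\ \text{ or }\int_0^t\|f\|^2ds\ge K\Big\}
\]
satisfy
\begin{equation}\label{thetaK}
\lim_{K\to\infty}\limsup_{\eps\to0}\P(\theta_K\le T+1)=0 .
\end{equation}

\section{Estimates for the transformed equation}\label{Section: estimates}

\subsection{Jacobian estimates}
Part (a) of the following theorem is due to Jerrard and Soner \cite{JS}. Part (b) combines their compactness theorem in dimension three with the product estimate of Sandier and Serfaty \cite[Theorems 1 and 3]{SSprod}.

\begin{theorem}\label{Theorem: Jacobian}
Let $D'\subset\R^2$ be a smooth bounded domain and $I$ a bounded open interval.
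\begin{enumerate}[(a),leftmargin=*]
\item If $\int_{D'}e(u_\eps)\le KL$, then along a subsequence $Ju_\eps$ converges in $\|\cdot\|_\flat$ to a finite sum $J=\pi\sum k_i\delta_{\xi_i}$ with $k_i\in\mathbb Z$, and $\mu(u_\eps)$ converges weakly to a measure $\mu\ge|J|$.
\item If $\sup_{s\in I}\int_{D'}e(w_\eps(s))+\int_{I\times D'}|\partial_sw_\eps|^2\le KL$, then $\Xi_\eps=(\ii\partial_sw_\eps,\nabla w_\eps)$ is precompact in the dual of $C_c^{0,1/2}(I\times D')$. If moreover $\int_{I\times D'}|\partial_sw_\eps|^2=o(L)$, then $\Xi_\eps\to0$ in this space.
\end{enumerate}
\end{theorem}

We need two consequences that hold up to the boundary.

\begin{lemma}\label{Lemma: boundary}
\begin{enumerate}[(a),leftmargin=*]
\item If $u$ is $H^2$-admissible, $E(u)\le KL$ and $\eps$ is small, then
\[
\Big|\int Z\cdot\jj(u)\,dx\Big|\le C_K\|Z\|_{C^1}(1+\|f\|),\qquad Z\in C_c^1(D;\R^2).
\]
\item Let $w_\eps(s)$ be admissible and satisfy the bound in Theorem \ref{Theorem: Jacobian}(b) on $D$. Let $Z\in C^\infty(\overline D;\R^2)$, tangent to $\partial D$ in the Neumann case. Then $s\mapsto\int_DZ\cdot\Xi_\eps\,dy$ is bounded in the dual of $C_c^{0,1/2}(I)$. It tends to zero there if $\int_{I\times D}|\partial_sw_\eps|^2=o(L)$.
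\end{enumerate}
\end{lemma}

\begin{proof}
In the Dirichlet case we extend all maps to a neighbourhood $D'$ of $\overline D$ by a fixed smooth $\mathbb S^1$-valued extension of $g$. Then $Ju$ and $\Xi_\eps$ vanish outside $D$, so Theorem \ref{Theorem: Jacobian} applies to test functions that need not vanish on $\partial D$. This proves (b) in that case.

In the Neumann case we extend $w_\eps$ by $w_\eps\circ\mathcal R$, where $\mathcal R$ is the reflection across $\partial D$ in normal coordinates. By a partition of unity we may assume that $Z$ is supported near $\partial D$, and we extend it by $|\det D\mathcal R|\,(D\mathcal R)^{-1}Z\circ\mathcal R$. The extension is Lipschitz because $Z$ is tangent, and it doubles the integral of $Z\cdot\Xi_\eps$. So (b) follows again.

For (a), write $Z=\nabla\zeta_1+\nabla^\perp\zeta_2$, with $\zeta_1=0$ on $\partial D$ in the Dirichlet case and $\partial_\nu\zeta_1=\zeta_2=0$ on $\partial D$ in the Neumann case. We can arrange $\|\zeta_1\|_{C^1}+\|\zeta_2\|_{C^1}\le C\|Z\|_{C^1}$. By \eqref{identities}, $\int\nabla\zeta_1\cdot\jj=-\int\zeta_1(\ii u,f)$. The term $\int\nabla^\perp\zeta_2\cdot\jj$ equals $-2\int\zeta_2Ju$ plus, in the Dirichlet case, a boundary integral of $\zeta_2$ against the tangential current of $g$. Theorem \ref{Theorem: Jacobian}(a) bounds it by $C_K\|\zeta_2\|_{C^1}$.
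\end{proof}

\subsection{Weighted energy}
Let $\K_r$ be the compact set of tuples $a$, with at most as many points as $a^0$, whose mutual distances and distances to $\partial D$ are at least $5r$. Fix a smooth nondecreasing function $\vartheta$ with $\vartheta(s)=s^2$ on $[0,r]$ and $\vartheta=2r^2$ on $[2r,\infty)$. For $a\in\K_r$ define
\[
\varphi(a,x)=2r^2+\sum_j\big(\vartheta(|x-a_j|)-2r^2\big),\qquad Y(a,u)=\int\varphi(a,\cdot)\,d\mu(u).
\]
The weight is comparable to $\dist(x,\{a_j\})^2$, and
\begin{equation}\label{weight}
|\nabla_x\varphi|^2+|\nabla_a\varphi|^2+|\D_\alpha\varphi|+|\D_\alpha^2\varphi|\le C_r\varphi .
\end{equation}
Indeed, on $B_r(a_j)$ we have $\D_\alpha\varphi=-2(x-a_j)\cdot(F_\alpha(x)-F_\alpha(a_j))$, and $F_\alpha$ and $(F_\alpha\cdot\nabla)F_\alpha$ are Lipschitz. Outside these balls $\varphi\ge r^2$.

Let $\A=\bigcup_jB_{2r}(a_j)\setminus B_r(a_j)$. By \eqref{identities}, the flux term in Lemma \ref{Lemma: Ito} is
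\begin{equation}\label{flux}
\begin{aligned}
\FF(a,u)&:=-\int\nabla\varphi\cdot(f,\nabla u)\,dx=\int\nabla^2\varphi:\TT\,dx\\
&\phantom{:}=-4\sum_j\int_{B_r(a_j)}V\,dx+\int_\A\nabla^2\varphi:\TT\,dx .
\end{aligned}
\end{equation}
Finally, fix $\chi_r\in C_c^\infty(B_{2r})$ with $\chi_r=1$ on $B_r$.

\begin{lemma}\label{Lemma: degree}
Let $a\in\K_r$, $E(u)\le KL$ and $Y(a,u)\le r^2/32$. There are integers $D_j$, the \emph{local degrees}, such that
\[
\frac1\pi\int\chi_r(x-a_j)Ju\,dx=D_j+o(1),\qquad
\Big\|Ju-\pi\sum_jD_j\delta_{a_j}\Big\|_\flat\le\sqrt{KY}+o(1),
\]
uniformly in $(a,u)$ as $\eps\to0$. For small $\eps$, the $D_j$ are constant along every continuous path in $\K_r\times H^1$ that satisfies the hypotheses.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence as in Theorem \ref{Theorem: Jacobian}(a), on which $a$ and $Y$ also converge. Then $|J|(D)\le K$ and $\int\varphi\,d|J|\le\lim Y$. Each atom of $J$ has mass at least $\pi$, so it lies in some $B_{r/4}(a_j)$. By the Cauchy-Schwarz inequality,
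\begin{equation}\label{firstmoment}
\int\dist(x,\{a_j\})\,d|J|\le(K\lim Y)^{1/2}.
\end{equation}
This proves both estimates. The last claim holds because $u\mapsto Ju$ is continuous from $H^1$ to $L^1$.
\end{proof}

\subsection{Relaxation of the phase}
For an $H^2$-admissible map $u$ put $q=(\ii u,f)=\dv\jj(u)$. Define $\Psi=\Psi(u)$ by
\[
\Delta\Psi=q,
\]
with $\Psi=0$ on $\partial D$ in the Dirichlet case and $\partial_\nu\Psi=0$ in the Neumann case. Then $\|\nabla\Psi\|\le C\|f\|$. The field $\nabla\Psi$ is the gradient part of the current. The next result holds whatever the vortices do.

\begin{proposition}\label{Prop: phase}
Under \eqref{data}, $\int_0^T\|\nabla\Psi(u(t))\|^2dt\to0$ in probability.
\end{proposition}

\begin{proof}
Let $\zeta_i$ be the normalized Dirichlet or Neumann eigenfunctions of $-\Delta$ with eigenvalues $\lambda_i>0$. For every $m$,
\[
\|\nabla\Psi\|^2\le\sum_{i\le m}\lambda_i^{-1}\Big(\int\zeta_iq\Big)^2+\lambda_{m+1}^{-1}\|f\|^2 .
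\]
By \eqref{thetaK} it suffices to fix $K$ and one eigenpair $(\zeta,\lambda)$, and to show that
\[
h(t)=\int\zeta q\,dx=-\int\nabla\zeta\cdot\jj(u)\,dx
\]
tends to zero in $L^2(0,T)$, in probability, on the event $\{\theta_K>T+1\}$. Fix $S\ge1$.

\emph{Step 1: one window.} Fix an outcome for which \eqref{modulus} holds, and consider those $\eps$ for which $\theta_K>T+1$. Let $t_0=t_0(\eps)\in[0,T]$ be arbitrary. For $s\in I=(0,3S)$ set
\[
t=t_0+s/L,\qquad\Phi^s=\Phi_t\circ\Phi_{t_0}^{-1},\qquad w(s)=u(t)\circ\Phi^s=v(t)\circ\Phi_{t_0}^{-1},
\]
and regard $f$, $q$ and $h$ as functions of $s$. Then $\Phi^s\to\mathrm{id}$ in $C^2$, uniformly in $s$, and $\partial_sw=f\circ\Phi^s$ by \eqref{veq}. Put
\[
\Lambda^2=1+\int_I\|f\|^2ds\le1+KL .
\]
We claim that
\begin{equation}\label{window}
\|h\|_{L^2(S,2S)}\le\Big(\frac2{\lambda S}+o(1)\Big)\Lambda .
\end{equation}

Let $\tilde h(s)=-\int\nabla\zeta\cdot\jj(w(s))\,dy$. A change of variables gives $\tilde h=-\int Z_s\cdot\jj(u)\,dx$, where $Z_s-\nabla\zeta$ has compact support in $D$ and tends to zero in $C^1$. By Lemma \ref{Lemma: boundary}(a),
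\[
\|\tilde h-h\|_{L^2(I)}=o(\Lambda).
\]
Next we use the identities
\[
\partial_s\jj(w)=\nabla(\ii w,\partial_sw)+2\Xi,\qquad\Xi=(\ii\partial_sw,\nabla w),\qquad(\ii w,\partial_sw)=q\circ\Phi^s .
\]
They give
\[
\tilde h'=-\lambda\int\zeta\,(q\circ\Phi^s)\,dy-2\mathcal V,\qquad\mathcal V(s)=\int\nabla\zeta\cdot\Xi\,dy .
\]
This is justified by mollification in $s$. No boundary term appears, because either $\partial_sw$ or $\partial_\nu\zeta$ vanishes on $\partial D$. Since $\int\zeta\,(q\circ\Phi^s)=h+o(1)\|f\|$, we obtain
\[
\tilde h'+\lambda\tilde h=-2\mathcal V+\mathcal E,\qquad\|\mathcal E\|_{L^2(I)}=o(\Lambda).
\]

Lemma \ref{Lemma: boundary}(b) applies to $w$ and $Z=\nabla\zeta$, and it shows that $\mathcal V/\Lambda\to0$ in the dual of $C_c^{0,1/2}(I)$. Indeed, along a subsequence either $\Lambda\to\infty$ while $\mathcal V$ stays bounded, or $\Lambda$ stays bounded and $\mathcal V\to0$.

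Choose $\eta\in C_c^\infty(I;[0,1])$ with $\eta=1$ on $(S,2S)$ and $|\eta'|\le2/S$, and let $H=\eta\tilde h$. Let $p\in H^1(\R)$ solve $-p'+\lambda p=H$. Then $\|p\|_{L^2}\le\lambda^{-1}\|H\|_{L^2}$ and $\|p\|_{C^{0,1/2}}\le C_\lambda\|H\|_{L^2}$. As $\|h\|_{L^2(I)}\le\Lambda$,
\[
\|H\|_{L^2}^2=\int(H'+\lambda H)p\,ds=\int\big(\eta'\tilde h+\eta\mathcal E-2\eta\mathcal V\big)p\,ds\le\Big(\frac2{\lambda S}+o(1)\Big)\Lambda\|H\|_{L^2}.
\]
This proves \eqref{window}. Since $t_0(\eps)$ was arbitrary, the error is uniform in $t_0$.

\emph{Step 2: summation.} Apply \eqref{window} with $t_0=iS/L$ for $0\le i\le LT/S$. The middle thirds of these windows cover $[S/L,T]$, and each time lies in at most three windows. Hence, almost surely,
\[
\limsup_{\eps\to0}\ \mathbf 1_{\{\theta_K>T+1\}}\int_{S/L}^Th^2dt\le\frac{4(3K+T)}{\lambda^2S^2}.
\]

\emph{Step 3: the initial layer.} Choose $r$ with $a^0\in\K_r$ and let $Y_0(t)=Y(a^0,u(t))$. By \eqref{weight},
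\[
-\int\varphi|f|^2dx-\int\nabla\varphi\cdot(f,\nabla u)\,dx\le CLY_0 .
\]
Lemma \ref{Lemma: Ito} with this fixed weight, Gronwall's inequality and \eqref{data} give
\[
\sup_{t\le S/L}\E\,Y_0(t\wedge\theta_K)\le e^{CS}\big(Y_0(0)+C_KS/L\big)\to0 .
\]
For $0<\ell<r$, split $D$ into $\bigcup B_\ell(a_j^0)$ and its complement. For $t\le\theta_K$ this yields
\[
h^2\le C\|\nabla u\|_{L^1}^2\le CL\big(K\ell^2+\ell^{-2}Y_0\big).
\]
Letting $\eps\to0$ and then $\ell\to0$, we find $\E\int_0^{(S/L)\wedge\theta_K}h^2dt\to0$. Since $S$ is arbitrary, the proposition follows.
\end{proof}

\section{Flux of the weighted energy}\label{Section: static}

This section is deterministic. In Sections \ref{Section: cores} and \ref{Section: outer} we consider a sequence $\eps\to0$ of $H^2$-admissible maps $u$ and tuples $a\in\K_r$ with
\begin{equation}\label{static}
E(u)\le KL,\qquad\|f\|\le L,\qquad Y(a,u)\le\delta_0:=\min(c_0,1)\,r^2/32 .
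\end{equation}
The constant $c_0$ is defined in \eqref{c0}. We pass to subsequences freely, and in these two subsections $C$ may depend on the sequence.

\subsection{Vortex cores}\label{Section: cores}
For $x\in\overline D$, the rescaled map $\hat u(y)=u(x+\eps y)$ satisfies $|\hat u|\le1$. It solves $\Delta\hat u+(1-|\hat u|^2)\hat u=\hat f$ with $\|\hat f\|_{L^2}\le\eps L$. Interior and boundary elliptic estimates bound $\hat u$ in $H^2$ on bounded sets, hence in $C^{0,1/2}$ and $W^{1,4}$. Therefore there is $c_0>0$, depending only on $D$ and $g$, such that
\begin{equation}\label{c0}
|u(x)|\le\tfrac12\quad\Longrightarrow\quad\int_{B_\eps(x)\cap D}V\ge c_0 .
\end{equation}
For every fixed $R$ we also have
\begin{equation}\label{local}
\int_{B_{R\eps}(x)\cap D}\big(e(u)+\eps^2|\nabla u|^4\big)\le C_R .
\end{equation}

\begin{lemma}\label{Lemma: cores}
Along a subsequence there are $R\ge1$, an integer $M\ge0$ and points $\xi_1,\dots,\xi_M\in\bigcup_jB_{r/4}(a_j)$, depending on $\eps$, such that
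\begin{enumerate}[(i),leftmargin=*]
\item $|\xi_i-\xi_l|/\eps\to\infty$ for $i\ne l$, and $|u|>\frac12$ on $D_\eps:=D\setminus\bigcup_iB_{R\eps}(\xi_i)$,
\item $\int_{B_{\sqrt\eps}(\xi_i)}V\le C$ for each $i$,
\item $\liminf_{\eps\to0}\sum_j\int_{B_r(a_j)}V\ge\pi M/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\partial D$ we have $\nu\cdot\TT\nu=-e$ in the Neumann case and $\nu\cdot\TT\nu=e-|\partial_{\rm tan} g|^2$ in the Dirichlet case. Testing $\dv\TT=(f,\nabla u)$ with a smooth extension of $\nu$ gives
\[
\int_{\partial D}e\le C\big(1+E+\|f\|\sqrt E\big)\le CL^{3/2}.
\]
Now test with $x-x_0$ on $B_s(x_0)\cap D$, for any $x_0\in\overline D$. Since $|\TT|\le Ce$ and $\mathbf n\cdot\TT\mathbf n\ge-e$, we obtain for a.e.\ $s$
\[
2\int_{B_s(x_0)\cap D}V\le s\int_{\partial B_s(x_0)\cap D}e+CsL^{3/2}.
\]
Divide by $s$ and integrate. For $0<s_1<s_2\le L^{-2}$ this gives
\begin{equation}\label{pohozaev}
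2\log\frac{s_2}{s_1}\int_{B_{s_1}(x_0)\cap D}V\le\int_{B_{s_2}(x_0)\cap D}e+CL^{-1/2}.
\end{equation}
The choice $s_1=4\sqrt\eps$, $s_2=L^{-2}$ shows that $\int_{B_{4\sqrt\eps}(x_0)\cap D}V\le C$ for all $x_0$. This proves (ii).

Let $\mathcal S=\{|u|\le\frac12\}$. For $x_0\in\mathcal S$, the choice $s_1=\eps$, $s_2=\sqrt\eps$ and \eqref{c0} give $\mu(B_{\sqrt\eps}(x_0)\cap D)\ge c_0-o(1)$. Hence $\varphi(a,x_0)\le r^2/32+o(1)$, so $\mathcal S\subset\bigcup_jB_{r/4}(a_j)$. It also follows that $\mathcal S$ is covered by boundedly many balls of radius $2\sqrt\eps$. By \eqref{c0} and the bound on $V$, a maximal $2\eps$-separated subset of $\mathcal S$ has boundedly many points. Along a subsequence, their mutual distances divided by $\eps$ either stay bounded or tend to infinity. Keeping one point $\xi_i\in\mathcal S$ from each bounded group and taking $R$ large gives (i).

Finally, $u(\xi_i+\eps y)$ subconverges locally uniformly to a solution of $-\Delta U=(1-|U|^2)U$ on $\R^2$ with $|U(0)|\le\frac12$. Brezis, Merle and Rivi\`ere \cite{BMR} proved that every entire solution satisfies $\int(1-|U|^2)^2=2\pi k^2$ with $k\in\{0,1,\dots,\infty\}$. Here $k\ne0$, so each core contributes at least $\pi/2$ to $\int V$ in the limit. This is (iii).
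\end{proof}

\subsection{Estimates outside the cores}\label{Section: outer}
Let $k_i$ be the degree of $u$ on $\partial B_{R\eps}(\xi_i)$. By the local bounds, $k_i$ is constant along a subsequence. Let $u_*$, $\jj_*$ and $\TT_*$ belong to $(\xi_i,k_i)$. By \eqref{jstar}, $|\jj_*(x)|\le C+C\sum_i|x-\xi_i|^{-1}$. On $D_\eps$ we can write
\[
u=\rho\,u_*e^{\ii\psi},\qquad\jj(u)=\rho^2(\jj_*+\nabla\psi),
\]
with $\rho=|u|$ and a single-valued function $\psi$. In the Dirichlet case we take $\psi=0$ on $\partial D$.

\begin{lemma}\label{Lemma: outer}
\begin{enumerate}[(i),leftmargin=*]
\item $\|Ju-\pi\sum_ik_i\delta_{\xi_i}\|_\flat\to0$.
\item $\int_{D_\eps}\big(|\nabla\psi|^2+|\nabla\rho|^2+V\big)\le C(1+\|\nabla\Psi\|^2)$.
\item If $\|\nabla\Psi\|\to0$, then $\int_\A|\TT-\TT_*|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{local} on the annuli $B_{2R\eps}(\xi_i)\setminus B_{R\eps}(\xi_i)$, we can extend $\psi$ to a function in $W^{1,4}(D)$ such that
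\begin{equation}\label{corebounds}
\|\nabla\psi\|_{L^4(D\setminus D_\eps)}\le C\eps^{-1/2},\qquad\|\jj\|_{L^{4/3}(D\setminus D_\eps)}+\|\jj_*\|_{L^{4/3}(D\setminus D_\eps)}\le C\eps^{1/2}.
\end{equation}
On $D_\eps$ we have $|\jj-\jj_*-\nabla\psi|\le C(1-\rho^2)|\nabla u|$. Together with \eqref{corebounds} this gives
\begin{equation}\label{L1}
\|\jj-\jj_*-\nabla\psi\|_{L^1(D)}\le C\eps L .
\end{equation}
Taking the curl proves (i).

For $\zeta\in W^{1,4}(D)$, vanishing on $\partial D$ in the Dirichlet case, we have
\begin{equation}\label{weakphase}
\int_D(\jj-\jj_*)\cdot\nabla\zeta=\int_D\nabla\Psi\cdot\nabla\zeta .
\end{equation}
On $D_\eps$ we have $\jj-\jj_*=\rho^2\nabla\psi-(1-\rho^2)\jj_*$. By Lemma \ref{Lemma: cores}(ii),
\[
\int_{D_\eps}(1-\rho^2)^2|\jj_*|^2\le C\sum_i\int_{B_{\sqrt\eps}(\xi_i)}V+C\eps L\le C .
\]
Take $\zeta=\psi$ in \eqref{weakphase} and use \eqref{corebounds} on the cores. This yields $\|\nabla\psi\|\le C(1+\|\nabla\Psi\|)$.

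The modulus satisfies
\[
\Delta\rho-\rho|\jj_*+\nabla\psi|^2+\eps^{-2}\rho(1-\rho^2)=(f,u/\rho)\quad\text{in }D_\eps ,
\]
and $(1-\rho)\partial_\nu\rho=0$ on $\partial D$. Let $\chi$ be a smooth function with $0\le\chi\le1$ that vanishes on the cores. Multiplication by $\chi^2(1-\rho)$ and Young's inequality give
\begin{equation}\label{moduluseq}
\int\chi^2\big(|\nabla\rho|^2+V\big)\le C\int\chi^2\big(\eps^2|\jj_*|^4+|\nabla\psi|^2+\eps^2|f|^2\big)+C\int(1-\rho)^2|\nabla\chi|^2 .
\end{equation}
Choose $\chi=1$ outside the balls $B_{2R\eps}(\xi_i)$, with $|\nabla\chi|\le C/\eps$. Since $\eps^2\int_{D_\eps}|\jj_*|^4\le C$, \eqref{moduluseq} and \eqref{local} prove (ii).

Now let $\|\nabla\Psi\|\to0$. In the Neumann case subtract from $\psi$ its mean value. Then $\psi$ is bounded in $H^1(D)$. By \eqref{L1} and \eqref{weakphase}, every weak limit is harmonic with homogeneous boundary condition, and is therefore zero. Thus $\psi\to0$ in $L^2$. Choose $\chi=1$ on $\A$, vanishing on $\bigcup_jB_{r/2}(a_j)$ and near $\partial D$, with bounded gradient. On its support $\jj_*$ is bounded. Taking $\zeta=\chi^2\psi$ in \eqref{weakphase} gives $\|\chi\nabla\psi\|\to0$. Then \eqref{moduluseq} gives $\int\chi^2(|\nabla\rho|^2+V)\to0$. Since
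\[
\nabla u\otimes\nabla u=\nabla\rho\otimes\nabla\rho+\rho^2(\jj_*+\nabla\psi)\otimes(\jj_*+\nabla\psi),
\]
part (iii) follows.
\end{proof}

\subsection{The flux inequality}
For a configuration $(a,d)$ write $|d|=\sum_j|d_j|$. Define
\[
\BB(a,u)=-\frac1\pi\sum_j\nabla_{a_j}W(a)\cdot\int\nabla_{a_j}\varphi\,d\mu(u),\qquad
\omega(u)=\|\nabla\Psi\|^2+L^{-1}\|f\|^2 .
\]

\begin{proposition}\label{Prop: flux}
Given $K$ and $r$, there are $\delta\in(0,\delta_0]$ and $c_1,C_1>0$ with the following properties. Let $a\in\K_r$, and let $u$ be $H^2$-admissible with $E(u)\le KL$ and $Y(a,u)\le\delta$.
\begin{enumerate}[(i),leftmargin=*]
\item If $\eps$ is small, then $\FF(a,u)\le C_1(1+\omega(u))$.
\item For every $\kappa>0$ there are $\eps_\kappa,C_\kappa>0$, independent of $(a,u)$, such that the following holds for $\eps<\eps_\kappa$. If $(a,d)$ is a configuration and the local degrees of $u$ are the $d_j$, then
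\[
\FF+\BB+c_1\big|L^{-1}E(u)-\pi|d|\big|\le C_1Y+\kappa+C_\kappa\,\omega(u).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{flux}, $\FF\le C\int_\A e$. If $\|f\|>L$, this is at most $CKL\le CK\omega$. If $\|f\|\le L$, Lemma \ref{Lemma: outer}(ii) shows that every sequence satisfying \eqref{static} has a subsequence on which $\int_\A e/(1+\|\nabla\Psi\|^2)$ is bounded. Hence this ratio is uniformly bounded for small $\eps$.

(ii) Let $n$ be the number of points of $a^0$ and set $c_1=(K+\pi n)^{-1}$. Suppose that the claim fails for some $\kappa$. Then there is a sequence $\eps\to0$ that violates the inequality with constants $C_\kappa\to\infty$. By (i) its left-hand side is at most $C(1+\omega)$, so $\omega\to0$. Thus \eqref{static} holds and $\|\nabla\Psi\|\to0$. We may assume that $d$ is fixed and that $a$, the $\xi_i$ and $Y$ converge, and we denote the limits by the same letters. It suffices to show that
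\begin{equation}\label{goal}
\limsup_{\eps\to0}\Big(\FF+\BB+c_1\big|L^{-1}E-\pi|d|\big|\Big)\le C_1Y ,
\end{equation}
where $\delta$ and $C_1$ do not depend on the sequence.

By \eqref{flux}, Lemma \ref{Lemma: cores}(iii) and Lemma \ref{Lemma: outer}(iii),
\begin{equation}\label{fluxlimit}
\limsup_{\eps\to0}\FF\le-2\pi M+\int_\A\nabla^2\varphi:\TT_* .
\end{equation}
Here $\TT_*$ is given by \eqref{jstar} with the limit points, some of which may coincide. By Lemma \ref{Lemma: outer}(i), the degrees of the cores in $B_r(a_j)$ add up to $d_j$. So this ball contains at least $|d_j|$ cores, and $M\ge|d|$.

We first record an identity. Let $z_j\in\overline{B_{r/4}(a_j)}$, and let $\TT_*^z$ belong to the configuration $(z,d)$. On $B_r(a_j)$ we have $\nabla^2\varphi:\TT_*^z=0$ and $\nabla\varphi=2(x-z_j)+2(z_j-a_j)$. Moreover $\int_{\partial B_s(z_j)}(x-z_j)\cdot\TT_*^z\mathbf n\to-\pi d_j^2$ as $s\to0$. Integration by parts and \eqref{force} give
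\begin{equation}\label{virial}
\int_\A\nabla^2\varphi:\TT_*^z=2\pi|d|-2\sum_j(z_j-a_j)\cdot\nabla_{z_j}W(z).
\end{equation}

\emph{Case 1: $M\ge|d|+1$.} Let $J=\pi\sum_i k_i\delta_{\xi_i}$ be the limit Jacobian. It has the same mass as $\pi\sum d_j\delta_{a_j}$ in each $B_r(a_j)$, and $|J|(D)\le K$. On $\A$ the kernel in \eqref{jstar} is Lipschitz in the position of the core. By \eqref{firstmoment}, $|\TT_*-\TT_*^a|\le C\sqrt Y$ on $\A$, where $C=C(K,r)$. By \eqref{weight}, also $|\BB|\le C\sqrt Y$ in the limit. Using \eqref{virial} with $z=a$, we see that the left-hand side of \eqref{goal} is at most
\[
-2\pi+C(K,r)\sqrt\delta+1 .
\]
We choose $\delta$ so small that this is negative.

\emph{Case 2: $M=|d|$.} Then $B_r(a_j)$ contains exactly one core, of degree $d_j$, if $d_j\ne0$, and none if $d_j=0$. Call its limit position $z_j$, and set $z_j=a_j$ if $d_j=0$. By \eqref{local} and Lemma \ref{Lemma: outer}(ii),
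\[
E(u)\le\frac12\int_{D_\eps}|\jj_*+\nabla\psi|^2+C\le\pi|d|L+C\sqrt L .
\]
Theorem \ref{Theorem: Jacobian}(a) then forces $\mu(u)\rightharpoonup\pi\sum_j|d_j|\delta_{z_j}$ on $\overline D$. Consequently
\[
L^{-1}E\to\pi|d|,\qquad Y=\pi|z-a|^2,\qquad\BB\to2\sum_j(z_j-a_j)\cdot\nabla_{a_j}W(a).
\]
By \eqref{fluxlimit} and \eqref{virial}, the left-hand side of \eqref{goal} is at most
\[
-2(z-a)\cdot\big(\nabla W(z)-\nabla W(a)\big)\le C_r|z-a|^2 .
\]
This proves \eqref{goal} after enlarging $C_1$.
\end{proof}

\section{Proof of convergence}\label{Section: proof}

We first justify Definition \ref{Defn: process} and prove Corollary \ref{Coro: global}. We then prove convergence between collisions, pass through one collision, and iterate.

\subsection{The vortex process}

\begin{lemma}\label{Lemma: limit}
Let $\tau$ be the maximal time of \eqref{SDE}. Almost surely on $\{\tau<\infty\}$, each $a_j(t)$ either converges in $D$ or satisfies $\dist(a_j(t),\partial D)\to0$ as $t\nearrow\tau$.
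\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(D)$. By \eqref{Wform}, the sum $\sum_j\nabla\zeta(a_j)\cdot\nabla_{a_j}W$ equals
\[
-\pi\sum_{j\ne l}d_jd_l\frac{(\nabla\zeta(a_j)-\nabla\zeta(a_l))\cdot(a_j-a_l)}{|a_j-a_l|^2}
\]
plus bounded terms, so it is bounded. Thus $\sum_j\zeta(a_j(t))$ is an It\^o process with bounded coefficients, and it converges as $t\nearrow\tau<\infty$. Using countably many $\zeta$, we find that $\sum_j\delta_{a_j(t)}$ converges vaguely in $D$ to a finitely supported measure. The set of accumulation points of $a_j(t)$ is connected and meets $D$ in a finite set. It is therefore a single point of $D$ or a subset of $\partial D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Coro: global}]
If all degrees equal one, then $W$ tends to $+\infty$ when two points meet or a point approaches $\partial D$, and so $W$ is bounded below \cite[Chapter I]{BBH}. The functions $\D_\alpha W$ and $\D_\alpha^2W$ are bounded. For the logarithmic terms in \eqref{Wform} this follows as in \eqref{weight}, and for the others it follows from the compact support of $F_\alpha$. It\^o's formula gives $\E\,W(a(t\wedge\tau'))\le W(a^0)+Ct$ for the exit time $\tau'$ of any compact set of configurations. Hence $\tau=\infty$ a.s., and Theorem \ref{Theorem: main} applies with $\sigma=T$.
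\end{proof}

Let $0=\tau_0<\tau_1<\dots$ be the successive maximal times in Definition \ref{Defn: process}. Let $\tau_{l,r}$ be the first exit time of $a$ from $\K_r$ after $\tau_l$, so that $\tau_{l,r}\nearrow\tau_{l+1}$ as $r\to0$. We write
\[
\Omega_l=\{\tau_l\le T,\ \tau_l<\tau^*\},\qquad\dd_\eps(t)=\dd(u(t);a(t),d(t)).
\]
The event $\Omega_l$ is determined at time $\tau_l$. Since $\|\nabla\Psi\|\le C\|f\|$, Proposition \ref{Prop: phase}, \eqref{thetaK} and bounded convergence give, for each $K$,
\begin{equation}\label{omega}
\E\int_0^{T\wedge\theta_K}\omega(u(t))\,dt\to0 .
\end{equation}

\subsection{Between collisions}

\begin{lemma}\label{Lemma: between}
Suppose that $\dd_\eps(\tau_l)\to0$ in probability on $\Omega_l$. Then for every $r>0$, in probability on $\Omega_l$,
\[
\sup_{\tau_l\le t\le\tau_{l,r}\wedge T}\dd_\eps(t)+\int_{\tau_l}^{\tau_{l,r}\wedge T}\big|L^{-1}E(u(t))-\pi|d(t)|\big|\,dt\to0 .
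\]
\end{lemma}

\begin{proof}
If $a(\tau_l)\notin\K_r$, there is nothing to prove. Fix $K$, take $\delta$ from Proposition \ref{Prop: flux}, and write $Y_t=Y(a(t),u(t))$. Let $\Omega'$ be the part of $\Omega_l\cap\{a(\tau_l)\in\K_r\}$ on which $\theta_K>\tau_l$, $Y_{\tau_l}\le\delta/2$, and the local degrees of $u(\tau_l)$ are $d(\tau_l)$. This event is determined at time $\tau_l$. By the hypothesis and \eqref{thetaK}, the discarded part has small probability when $K$ is large and $\eps$ is small. On $\Omega'$ let
\[
\theta=\tau_{l,r}\wedge T\wedge\theta_K\wedge\inf\{t\ge\tau_l:Y_t\ge\delta\}.
\]
By Lemma \ref{Lemma: degree}, the local degrees remain equal to $d(\tau_l)$ on $[\tau_l,\theta]$.

We apply Lemma \ref{Lemma: Ito}, drop the term $-\int\varphi|f|^2$, and use \eqref{weight} and Proposition \ref{Prop: flux}(ii). For $\eps<\eps_\kappa$ we obtain on $[\tau_l,\theta]$
\begin{equation}\label{gronwall}
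dY+c_1\big|L^{-1}E-\pi|d|\big|\,dt\le(CY+\kappa+C_\kappa\omega)\,dt+\sum_\alpha G_\alpha\,dB^\alpha,\qquad|G_\alpha|\le CY,
\end{equation}
where $C$ does not depend on $\kappa$. Let $y(t)=\E[\mathbf 1_{\Omega'}\mathbf 1_{\{\tau_l\le t\}}Y_{t\wedge\theta}]$. We have $\E[\mathbf 1_{\Omega'}Y_{\tau_l}]\to0$ by bounded convergence. Hence \eqref{gronwall} and \eqref{omega} give
\[
y(t)\le C\int_0^ty(s)\,ds+\kappa T+o(1).
\]
Since $\kappa$ is arbitrary, $\sup_{t\le T}y(t)\to0$. The quadratic variation of the martingale in \eqref{gronwall} then has expectation at most $C\delta\int_0^Ty\,dt$, which tends to zero. Using \eqref{gronwall} once more, with Doob's inequality, we get
\[
\E\,\mathbf 1_{\Omega'}\Big[\sup_{[\tau_l,\theta]}Y+\int_{\tau_l}^\theta\big|L^{-1}E-\pi|d|\big|\,dt\Big]\to0 .
\]
In particular, the probability that $Y$ reaches $\delta$ tends to zero. Lemma \ref{Lemma: degree} turns the bound on $Y$ into a bound on $\dd_\eps$. Finally let $K\to\infty$.
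\end{proof}

\subsection{Across a collision}
Near a collision the drift in \eqref{SDE} is unbounded, so we use weights with fixed centres.

\begin{lemma}\label{Lemma: confinement}
Fix $K$, $r$, a deterministic $c\in\K_r$ and $0<\eta\le\delta/2$. Let $\mathcal N_h$ be the event that there are $s<t\le T\wedge\theta_K$ with $t-s\le h$, $Y(c,u(s))\le\eta$ and $Y(c,u(t))\ge2\eta$. Then
\[
\lim_{h\to0}\limsup_{\eps\to0}\P(\mathcal N_h)=0 .
\]
\end{lemma}

\begin{proof}
We may take $t$ to be the first time after $s$ at which $Y(c,u)=2\eta$. Then $Y(c,u)\le\delta$ on $[s,t]$. Lemma \ref{Lemma: Ito} with the fixed weight $\varphi(c,\cdot)$ and Proposition \ref{Prop: flux}(i) give
\[
\eta\le Ch+C\int_0^{T\wedge\theta_K}\omega\,dt'+|\mathcal M_t-\mathcal M_s| .
\]
Here $\mathcal M$ is the martingale part stopped at $\theta_K$. Its integrands are bounded uniformly in $\eps$, so its modulus of continuity is tight. The claim follows from \eqref{omega}.
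\end{proof}

\begin{lemma}\label{Lemma: across}
Under the hypothesis of Lemma \ref{Lemma: between}, $\sup_{\tau_l\le t\le\tau_{l+1}}\dd_\eps(t)\to0$ in probability on $\Omega_{l+1}$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_{l+1}$ and work on $\Omega_{l+1}$. Given $\kappa>0$, we choose parameters in the following order. Each choice discards an event of probability at most $\kappa$ when $\eps$ is small.

First choose $K$ such that $\theta_K>T$. Next choose $r$ such that the merged configuration satisfies $a(\tau)\in\K_{2r}$. Let $C_0=C_0(r)$ be such that $\varphi(c,x)\le C_0\dist(x,\{c_i\})^2$ for $c\in\K_r$. Let $\ell<r$ be so small that $\eta:=4C_0K\ell^2\le\delta/2$. Take a finite set $\mathcal C\subset\K_r$ such that every element of $\K_{2r}$ is within $\ell/2$ of an element of $\mathcal C$ with the same number of points. Let $c\in\mathcal C$ be such an element for $a(\tau)$.

By Lemma \ref{Lemma: confinement}, choose $h$ such that $\mathcal N_h$ fails for all elements of $\mathcal C$. By Lemma \ref{Lemma: limit}, choose $r'$ such that $s=\tau_{l,r'}$ lies in $(\tau-h,\tau)$ and, for $s\le t<\tau$, every $a_j(t)$ is within $\ell$ of the point $c_i$ that corresponds to its limit.

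By Lemma \ref{Lemma: between}, $\sup_{[\tau_l,s]}\dd_\eps\to0$ in probability. Hence, with probability tending to one,
\[
Y(c,u(s))\le2C_0\dd_\eps(s)+2C_0K\ell^2\le\eta ,
\]
and the local degrees of $u(s)$ at $c$ are the merged degrees $d(\tau)$. Since $\mathcal N_h$ fails, $Y(c,u(t))\le2\eta$ on $[s,\tau]$. By Lemma \ref{Lemma: degree}, the local degrees do not change on this interval, and
\[
\sup_{[s,\tau]}\dd_\eps\le C(K,r)\,\ell+o(1).
\]
As $\ell$ and $\kappa$ are arbitrary, the lemma follows.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{Theorem: main}]
By \eqref{data}, the hypothesis of Lemma \ref{Lemma: between} holds for $l=0$. By Lemma \ref{Lemma: across} and induction it holds for every $l$, and there are at most $n$ steps, where $n$ is the number of points of $a^0$.

On the event $\{\tau_l\le\sigma<\tau_{l+1}\}\subset\Omega_l$, Lemma \ref{Lemma: across} gives convergence on $[0,\tau_l]$. Lemma \ref{Lemma: between} gives convergence on $[\tau_l,\tau_{l,r}\wedge T]$, and this interval contains $\sigma$ outside an event whose probability tends to zero as $r\to0$. This proves (a).

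For (b), Lemma \ref{Lemma: between} controls the integral over the intervals $[\tau_l,\tau_{l,r}\wedge T]$. The length of the remaining part of $[0,\sigma]$ tends to zero a.s.\ as $r\to0$. On $\{\theta_K>T\}$ the integrand is at most $K+\pi n$, so \eqref{thetaK} completes the proof.
\end{proof}

\section{Concluding remarks}\label{Section: remarks}

Theorem \ref{Theorem: main} covers the annihilation of a vortex-antivortex pair, as well as larger collisions such as $(+,-,+)$. It stops when a vortex reaches the boundary or a degree of modulus at least two is formed. The restriction on the degrees enters in Proposition \ref{Prop: flux}. A cluster of net degree $k$ contributes $2\pi k^2$ to the flux, and each of its cores contributes at most $-2\pi$. These terms need not compensate when $|k|\ge2$, which reflects the possibility of splitting. We also do not treat initial data that carry energy of order $L$ away from finitely many interior points.

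Transport noise raises the expected energy at a rate of order $L$, yet it leaves no additional drift in \eqref{SDE}. The proof gives two reasons. The energy injected at a vortex is invisible to a weight that vanishes there, by \eqref{weight}. The phase waves decay on the time scale $1/L$, by Proposition \ref{Prop: phase}. Both steps use the damping, so the argument does not apply to the Gross-Pitaevskii equation. Since Sections \ref{Section: estimates} and \ref{Section: static} rely on compactness, we obtain no rate of convergence.

\begin{thebibliography}{99}

\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg-Landau Vortices}, Birkh\"auser, 1994.

\bibitem{BOS1} F. Bethuel, G. Orlandi and D. Smets, Collisions and phase-vortex interactions in dissipative Ginzburg-Landau dynamics, \emph{Duke Math. J.} 130 (2005), 523--614.

\bibitem{BOS2} F. Bethuel, G. Orlandi and D. Smets, Quantization and motion law for Ginzburg-Landau vortices, \emph{Arch. Ration. Mech. Anal.} 183 (2007), 315--370.

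\bibitem{BMR} H. Brezis, F. Merle and T. Rivi\`ere, Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$, \emph{Arch. Ration. Mech. Anal.} 126 (1994), 35--58.

\bibitem{CM} O. Chugreeva and C. Melcher, Vortices in a stochastic parabolic Ginzburg-Landau equation, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 5 (2017), 113--143; arXiv:1601.01926.

\bibitem{GJM} B. Goldys, C. Jiao and C. Melcher, Pathwise solvability and bubbling in 2D stochastic Landau-Lifshitz-Gilbert equations, arXiv preprint, April 2025.

\bibitem{JSdyn} R. L. Jerrard and H. M. Soner, Dynamics of Ginzburg-Landau vortices, \emph{Arch. Ration. Mech. Anal.} 142 (1998), 99--125.

\bibitem{JS} R. L. Jerrard and H. M. Soner, The Jacobian and the Ginzburg-Landau energy, \emph{Calc. Var. Partial Differential Equations} 14 (2002), 151--191.

\bibitem{JSpirn} R. L. Jerrard and D. Spirn, Refined Jacobian estimates and Gross-Pitaevsky vortex dynamics, \emph{Arch. Ration. Mech. Anal.} 190 (2008), 425--475.

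\bibitem{Kunita} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{Lin} F.-H. Lin, Some dynamical properties of Ginzburg-Landau vortices, \emph{Comm. Pure Appl. Math.} 49 (1996), 323--359.

\bibitem{RW} M. R\"oger and H. Weber, Tightness for a stochastic Allen-Cahn equation, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013), 175--203; arXiv:0911.5706.

\bibitem{SSprod} E. Sandier and S. Serfaty, A product-estimate for Ginzburg-Landau and corollaries, \emph{J. Funct. Anal.} 211 (2004), 219--244.

\bibitem{SSgamma} E. Sandier and S. Serfaty, Gamma-convergence of gradient flows with applications to Ginzburg-Landau, \emph{Comm. Pure Appl. Math.} 57 (2004), 1627--1672.

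\bibitem{Serfaty} S. Serfaty, Vortex collisions and energy-dissipation rates in the Ginzburg-Landau heat flow, Parts I and II, \emph{J. Eur. Math. Soc.} 9 (2007), 177--217 and 383--426.

\bibitem{Struwe} M. Struwe, On the asymptotic behavior of minimizers of the Ginzburg-Landau model in 2 dimensions, \emph{Differential Integral Equations} 7 (1994), 1613--1624.

\bibitem{Weber} H. Weber, On the short time asymptotic of the stochastic Allen-Cahn equation, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 46 (2010), 965--975.

\bibitem{XZ} W. Xu and S. Zhou, Generalised stochastic curvature flow in $d\ge2$, and sharp interface limit for the stochastic Allen-Cahn equation with nonlinear diffusion, arXiv:2608.11695.

\end{thebibliography}

\end{document}
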